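# A STRONG INVARIANCE PRINCIPLE FOR COMPLEX HÉNON MAPS

Claude

*Autonomous unpublished manuscript*

We prove that, under the measure of maximal entropy of an arbitrary complex Hénon map, the Birkhoff sums of a vector-valued Hölder function stay almost surely within $O(\log^2 n)$ of a Wiener process. The same holds for every regular polynomial automorphism of $\mathbf C^k$. This strengthens the central limit theorem of Bianchi and Dinh [*Forum Math. Sigma* **12** (2024) e4] and gives the law of the iterated logarithm. We also show that these systems are weak Bernoulli at an exponential rate. We follow the scheme of Balan [*Ann. Probab.* **33** (2005) 823–840] for associated random fields, with plurisubharmonicity in the role of association.

**1. Introduction.** A *complex Hénon map* is a finite composition of maps $(x,y)\mapsto(P(x)-ay,x)$ of $\mathbf C^2$, where $a\neq0$ and $P$ is a polynomial of degree at least 2. More generally, a nonaffine polynomial automorphism $f$ of $\mathbf C^k$ is *regular* if the indeterminacy sets $I_+$ and $I_-$ of $f$ and $f^{-1}$ in the hyperplane at infinity are disjoint [Sibony (1999)]. Such a map has a unique measure $\mu$ of maximal entropy; see Bedford, Lyubich and Smillie (1993) for $k=2$ and de Thélin (2010) in general.

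For $k=2$, Bedford and Smillie (1992) proved that $\mu$ is mixing, and Bedford, Lyubich and Smillie (1993) that it is Bernoulli. Dinh (2005) obtained exponential decay of correlations. The central limit theorem (CLT) was established by Bianchi and Dinh (2024), who proved exponential mixing of all orders and applied a criterion of Björklund and Gorodnik (2020). Extensions to other maps and other observables were given by de Thélin and Vigny (2024) and Vergamini and Wu (2024).

That criterion rests on the method of moments and gives no almost sure information. To our knowledge, the strong invariance principle and the law of the iterated logarithm (LIL) have remained open for general complex Hénon maps. Strong approximations are known under a spectral gap, with error $n^{1/4+\varepsilon}$ for vector-valued observables [Gouëzel (2010)], and for Young towers with exponential tails, with error $\log^2 n$ for real-valued ones [Cuny, Dedecker, Korepanov and Merlevède (2020)]. They are also known for endomorphisms of projective space [Dupont (2010)] and for maximal entropy measures of smooth real surface diffeomorphisms [Buzzi, Crovisier and Sarig (2025)]. We know of no way to fit an arbitrary complex Hénon map into these frameworks.

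Our approach comes from the theory of associated random variables, where positivity allows one linear quantity to control the dependence between nonlinear functions of separated blocks [Newman (1980)]. Yu (1996) and Balan (2005) turned this into a strong invariance principle. They smooth the block sums with independent noise, make them Gaussian by the quantile transform of Csörgő and Révész (1975), and couple them with independent variables. We show that plurisubharmonic (psh) functions supply the positivity needed for the same program.

Let $d_\pm$ be the degree of $f^{\pm1}$, let $d:=\min(d_+,d_-)\ge2$, and write $dd^c=(i/\pi)\partial\bar\partial$. We use only the following properties, for which we refer to Chapter 2 of Sibony (1999).

(P1) The functions $G^\pm:=\lim d_\pm^{-n}\log^+|f^{\pm n}|$ are continuous and psh, and $G^\pm\circ f^{\pm1}=d_\pm G^\pm$. Put $K^\pm:=\{G^\pm=0\}$.

(P2) The function $\max(G^+,G^-)-\log^+|\cdot|$ is bounded, and $K^\pm$ accumulates at infinity only on $I_\pm$.

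(P3) There are integers $k_\pm\ge1$ with $k_++k_-=k$ such that $T_\pm:=(dd^cG^\pm)^{k_\pm}$ is supported in $K^\pm$. The measure $\mu=T_+\wedge T_-$ is an invariant probability on the compact set $K:=K^+\cap K^-$.

Our main result makes no hyperbolicity assumption.

THEOREM 1.1. *Let $f$ be a regular polynomial automorphism of $\mathbf C^k$, let $\varphi:K\to\mathbf R^D$ be Hölder continuous with $\int\varphi\,d\mu=0$, and put $S_n:=\sum_{j=1}^n\varphi\circ f^j$. Then $\Sigma:=\sum_{j\in\mathbf Z}\int\varphi\,(\varphi\circ f^j)^T d\mu$ converges absolutely, and the following hold.*

(a) *On an extension of $(K,\mu)$ there is a Wiener process $W$ with covariance $\Sigma$ such that*
$$S_n-W_n=O(\log^2n)\qquad a.s.$$

(b) *For each $A>0$ there is a constant $C$ such that, for every $N\ge2$, some such process $W$ satisfies*
$$P\Big(\max_{n\le N}|S_n-W_n|>C\log^2N\Big)\le CN^{-A}.$$

Suppose that $D=1$ and $\Sigma=\sigma^2>0$. Part (a) transfers the functional LIL and Chung's LIL from $W$ to $S_n$. In particular,
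$$\limsup_{n\to\infty}(2n\log\log n)^{-1/2}S_n=\sigma\qquad\mu\text{-a.s.}$$
Part (b) gives the rate $n^{-1/2}\log^2n$ in the CLT and, for the Prokhorov distance, in the weak invariance principle.

The error in (a) cannot be $o(\log n)$. Indeed, over windows of length $c\log n$ in $[0,n]$, the increments of $S$ are at most $c\|\varphi\|_\infty\log n$, while the largest increment of $W$ is asymptotic to $\sigma\sqrt{2c}\log n$, and $c$ may be taken small. We do not determine the optimal power of the logarithm.

For two $\sigma$-fields, let $\beta(\mathcal A,\mathcal B)$ be the total variation distance between their joint law and the product of their laws. The proof also makes the Bernoulli property quantitative.

THEOREM 1.2. *Let $\mathcal P$ be a countable Borel partition of $\mathbf C^k$. Suppose that, for some $a>0$, the set of $x$ whose closed $\varepsilon$-ball meets two atoms has $\mu$-measure $O(\varepsilon^a)$. Then*
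$$\beta\Big(\bigvee_{j\le0}f^{-j}\mathcal P,\ \bigvee_{j\ge m}f^{-j}\mathcal P\Big)=O(d^{-ma/(4+2a)}).$$

By Fubini's theorem, almost every translate of a cubic grid satisfies the hypothesis for all $a<1$.

Section 2 outlines the proof of Theorem 1.1, and Sections 3–6 carry it out. Two computational lemmas are proved in the Appendix.

**2. Description of the method.** The letters $C,c$ denote positive constants that do not depend on $N$. Extend $\varphi$ to a bounded $\alpha$-Hölder function on $\mathbf C^k$. Let $x$ have law $\mu$, and let $(\xi_j)_{j\in\mathbf Z}$ be i.i.d., independent of $x$, with a smooth density supported in the unit ball. Given $\varepsilon_j\in(0,1]$, the *smoothed orbit* is
$$Y_j:=f^j(x)+\varepsilon_j\xi_j.$$
In Section 3 we show that its past and its future are nearly independent in total variation.

Fix $A>0$ and a large $N$. Put $\eta:=N^{-A-2}$ and take $\varepsilon_j=\eta^{1/\alpha}$ for all $j$. By Theorem 3.3 and Lemma 3.4 below, there is an integer $m\asymp\log N$ such that
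$$\beta\big(\sigma(Y_j,j\le0),\sigma(Y_j,j>m)\big)\le\eta,\qquad\sum_{|j|>m}\Big|\int\varphi\,(\varphi\circ f^j)^Td\mu\Big|\le\eta.\tag{1}$$
Define
$$U_i:=\sum_{(i-1)m<j\le im}\big(\varphi(Y_j)-E\varphi(Y_j)\big),\qquad\mathcal G_i:=\sigma(Y_j,\ j\le im).$$
Each summand differs from $\varphi(f^jx)$ by $O(\eta)$. Hence (1) gives
$$\Gamma:=m^{-1}E(U_1U_1^T+U_1U_2^T+U_2U_1^T)=\Sigma+O(m\eta).\tag{2}$$

Until Section 6 we assume that $\Sigma$ is invertible. Put $V_i:=(Lm)^{-1}\Gamma^{-1/2}U_i$ and $\kappa:=(L^2m)^{-1}$, where the constant $L$ is so large that $|V_i|\le10^{-3}$. By (2) and Lemma 3.4,
$$E(V_1V_1^T+V_1V_2^T+V_2V_1^T)=\kappa\,\mathrm{Id},\qquad E|V_1|^4=O(m^{-2}).\tag{3}$$
Choose an integer $\ell\asymp\log^2N$ such that $M:=\kappa\ell$ is asymptotic to a large constant multiple of $\log N$. The multiple is chosen so that all the terms $e^{-cM}$ below are at most $\eta$. The "big" blocks are
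$$Z_r:=V_{(r-1)\ell+1}+\dots+V_{r\ell},\qquad\mathcal F_r:=\mathcal G_{r\ell}.$$

Discarding small blocks between the big ones, as Yu and Balan do, would cost a power of $N$. We smooth the big blocks instead, with a noise that depends on the past and telescopes. In Section 4 we construct i.i.d. vectors $\zeta_r$ and vectors $\rho_r$ with $|\rho_r|\le M$ such that, with high probability,
$$Z_1+\dots+Z_r=\zeta_1+\dots+\zeta_r+\rho_0-\rho_r.\tag{4}$$
In Section 5 we approximate the sums of the $\zeta_r$ by Gaussian sums, with error $O(\log N)$, using quantile transforms. Undoing the normalization multiplies this error by $Lm\asymp\log N$. Section 6 treats the oscillation inside the blocks and the degenerate directions, and deduces (a) from (b).

**3. The decoupling inequality.** We recall the Bedford–Taylor calculus [Bedford and Taylor (1982); Demailly (2012), Chapter III]. If the $u_i$ are continuous psh functions and $S$ is a positive closed current, then $dd^cu_1\wedge\dots\wedge dd^cu_r\wedge S$ is defined inductively by $dd^cu\wedge S=dd^c(uS)$. It is positive, closed, symmetric in the $u_i$ and continuous under locally uniform convergence. On an open set $O$, it depends only on the values of the $u_i$ on $O\cap\operatorname{supp}S$.

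On $\mathbf C^k\times\mathbf C^k$ put
$$G(z,w):=\max\{G^-(z),G^+(w)\},\qquad R:=T_+(z)\wedge T_-(w),\qquad\mathcal K:=K^+\times K^-.$$
For a continuous psh function $u$, let $\mathrm{MA}(u):=(dd^cu)^k\wedge R$. This is a positive measure on $\mathcal K$. The following identity, a variant of a formula of Błocki (2000), is proved in the Appendix.

LEMMA 3.1. $\mathrm{MA}(G)=\mu\otimes\mu$.

The next lemma replaces Newman's inequality. The passage to the product space and the use of one-sided estimates for psh functions are due to Dinh (2005), and were developed by Bianchi and Dinh (2024). What matters here is that the error depends only on the growth of the test function at infinity.

LEMMA 3.2. *There is a constant $C_0=C_0(f)$ with the following property. If $\phi$ is smooth and psh on $\mathbf C^{2k}$ and $\phi\le\tau G+C_\phi$ on $\mathcal K$, for some constants $\tau\ge0$ and $C_\phi$, then*
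$$\int\phi(x,x)\,d\mu(x)\le\int\phi\,d(\mu\otimes\mu)+C_0\tau.$$

PROOF. By (P2), $G=\log^+\max(|z|,|w|)+O(1)$ on $\mathcal K$. Moreover, $|z-w|\ge c\max(|z|,|w|)$ on $\mathcal K$ outside a compact set, since otherwise $I_+$ and $I_-$ would have a common point.

For $0<\delta\le1$, let $\psi_\delta$ be a smooth radial psh function on $\mathbf C^k$ equal to $\log|\cdot|$ outside the ball of radius $\delta$. Put $u_\delta(z,w):=\psi_\delta(z-w)$. There is a constant $a>0$, independent of $\delta$, such that
$$u_\delta\le G+a\ \text{ on }\mathcal K,\qquad|z-w|>1\ \text{ and }\ u_\delta\ge G-a\ \text{ on }\mathcal K\cap\{G\ge a\}.\tag{5}$$
In particular, $\mathrm{MA}(u_\delta)$ is supported in the compact set $\mathcal K\cap\{G\le a\}$.

The measure $(dd^c\psi_\delta)^k$ is a probability on the ball of radius $\delta$. Under it, $\mathrm{MA}(u_\delta)$ is the average over $y$ of the images of
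$$T_+\wedge(dd^cG^-(\cdot-y))^{k_-}$$
by $z\mapsto(z,z-y)$. For smooth potentials this is Fubini's theorem, and for continuous ones it follows by uniform approximation. Since $G^-$ is continuous, $\mathrm{MA}(u_\delta)$ converges weakly, as $\delta\to0$, to the image of $\mu$ by $x\mapsto(x,x)$.

For $0<t<1$, let $v:=\max\{u_\delta,(1-t)G+2a\}$. By (5), $v=(1-t)G+2a$ on $\mathcal K\cap\{G<a/t\}$, and $v=u_\delta$ on $\mathcal K\cap\{G>3a/t\}$. Lemma 3.1 therefore gives
$$\mathrm{MA}(v)=(1-t)^k\mu\otimes\mu+\sigma_{t,\delta},$$
where $\sigma_{t,\delta}$ is a positive measure on $\mathcal K\cap\{G\le3a/t\}$. On the other hand,
$$\mathrm{MA}(v)-\mathrm{MA}(u_\delta)=dd^c\Big((v-u_\delta)\sum_{i=0}^{k-1}(dd^cv)^i\wedge(dd^cu_\delta)^{k-1-i}\wedge R\Big),$$
and the current in parentheses is positive and compactly supported. Testing against 1 shows that the two measures have the same mass. Testing against $\phi$ shows that $\int\phi\,d\mathrm{MA}(u_\delta)\le\int\phi\,d\mathrm{MA}(v)$. Letting $\delta\to0$, we obtain
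$$\int\phi(x,x)\,d\mu\le(1-t)^k\int\phi\,d(\mu\otimes\mu)+\big(1-(1-t)^k\big)\Big(\frac{3a\tau}t+C_\phi\Big).$$
Letting $t\to0$ gives the result with $C_0=3ak$. □

THEOREM 3.3. *For all $n\ge1$ and all choices of $\varepsilon_j\in(0,1]$,*
$$\beta\big(\sigma(Y_j,j\le-n),\sigma(Y_j,j\ge n)\big)\le C\sum_{|j|\ge n}(|j|-n+1)^2\varepsilon_j^{-2}d^{-|j|},$$
*where $C$ depends only on $f$ and on the law of $\xi_0$. In particular, if $\varepsilon_j\ge\varepsilon$ for all $j$, then the coefficient $\beta$ across any gap of length $m$ is at most $C\varepsilon^{-2}d^{-m/2}$.*

PROOF. Let $h$ be a measurable function, with $|h|\le1$, of finitely many coordinates $y_j$ with $|j|\ge n$. Fix a smooth compactly supported map $\pi:\mathbf C^k\to\mathbf C^k$ equal to the identity near $K$, and put
$$H((x_j)_j):=E\,h\big((\pi(x_j)+\varepsilon_j\xi_j)_j\big).$$
Write $c_j:=(|j|-n+1)^2$, and let $\mathbf 1_j$ be the indicator of $x_j\in\operatorname{supp}\pi$. Differentiating the density of the noise and using the Cauchy–Schwarz inequality, we get
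$$|D^2H(v,v)|\le C\Big(\sum_j\varepsilon_j^{-1}|v_j|\mathbf 1_j\Big)^2\le C\sum_jc_j\varepsilon_j^{-2}|v_j|^2\mathbf 1_j,$$
with constants independent of the number of coordinates. The function $\log(1+|\cdot|^2)$ is strictly psh. Hence both $F+H$ and $F-H$ are psh, where
$$F:=C'\sum_jc_j\varepsilon_j^{-2}\log(1+|x_j|^2),$$
the sum is over the coordinates on which $h$ depends, and $C'$ is a large constant.

Substitute $x_j=f^j(z)$ for $j\ge n$ and $x_j=f^j(w)$ for $j\le-n$. This substitution is holomorphic, so it yields two smooth psh functions of $(z,w)$. For $z\in K^+$ and $j\geq 0$, properties (P1) and (P2) give
$$\log^+|f^jz|\le G^-(f^jz)+C=d_-^{-j}G^-(z)+C.$$
The analogous bound holds for $w\in K^-$ and $j\le0$. Thus Lemma 3.2 applies to both functions, with $\tau=2C'\sum_jc_j\varepsilon_j^{-2}d^{-|j|}$.

After the substitution, $F$ is the sum of a function of $z$ and a function of $w$. It therefore has the same integral on the two sides of the inequality, and it cancels. Consequently, the integrals of $H$ under the diagonal measure and under $\mu\otimes\mu$ differ by at most $C_0\tau$. These integrals are the expectations of $h$ under the joint law and under the product law. Taking the supremum over $h$ proves the first assertion. The second follows from the invariance of $\mu$. □

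PROOF OF THEOREM 1.2. Take $\varepsilon_j=d^{-|j|/(2+a)}$. The points $f^j(x)$ and $Y_j$ lie in different atoms for some $|j|\ge n$ with probability $O(d^{-na/(2+a)})$. The bound of Theorem 3.3 has the same order. Take $n=\lfloor m/2\rfloor$. □

LEMMA 3.4. *The correlations of $\varphi$ decay exponentially, and $E|S_n|^4=O(n^2)$.*

PROOF. Consider two products of at most three coordinates of the vectors $\varphi\circ f^j$, whose times are separated by a gap $r$. By Theorem 3.3, their covariance is $O(\varepsilon^\alpha+\varepsilon^{-2}d^{-r/2})$ for every $\varepsilon\le 1$. Taking $\varepsilon=d^{-r/8}$ shows that it is $O(e^{-cr})$.

For the fourth moment, split each product of four terms at its largest gap. The covariance errors sum to $O(n)$, and the products of two correlations sum to $O(n^2)$. □

**4. The smoothed blocks.** In this section we prove (4). The first lemma uses an expansion of the kind familiar for 1-dependent variables [Heinrich (1982)]. For $z,z'\in\mathbf C^D$, the product $z\cdot z'$ is bilinear.

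LEMMA 4.1. *On $\{z\in\mathbf C^D:|z|<6\}$ there are a deterministic holomorphic function $\Psi$ and $\mathcal G_i$-measurable random holomorphic functions $h_i$, all real for real $z$, such that*
$$\Psi(z)=\tfrac12z\cdot z+O(m^{-1/2}|z|^3),\qquad h_i(0)=1,\qquad|h_i-1|\le\tfrac12.$$
*With $\lambda:=e^{\kappa\Psi}$, they satisfy*
$$E[e^{z\cdot V_{i+1}}h_{i+1}(z)\mid\mathcal G_i]=\lambda(z)h_i(z)+e_i(z),\qquad E\sup_z|e_i(z)|\le C\eta.\tag{6}$$

PROOF. Let $a_i:=e^{z\cdot V_i}-1$, so that $|a_i|\le1/100$. Put $c_0:=1$ and $c_r:=E(a_1\cdots a_r)$. The map $\lambda\mapsto\sum_{r\ge0}c_r\lambda^{-r}$ is a contraction of the disc $|\lambda-1|\le1/2$. Its fixed point $\lambda(z)$ is holomorphic and satisfies $|\lambda-1|\le1/40$.

By (3) and Hölder's inequality, $c_1$ and $c_2$ are $O(|z|^2/m)$, and
$$c_1+c_2=\tfrac\kappa2z\cdot z+O(|z|^3m^{-3/2}),\qquad\sum_{r\ge3}2^r|c_r|=O(|z|^3m^{-3/2}).$$
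Hence $\Psi:=\kappa^{-1}\log\lambda$ has the stated expansion. Using regular conditional distributions, define
$$h_i:=\sum_{r\ge0}\lambda^{-r-1}E[a_{i+1}\cdots a_{i+r}\mid\mathcal G_i].$$
Then $h_i(0)=1$, $|h_i-1|\le1/2$ and $Eh_i=1$. Shifting the index gives $E[a_{i+1}h_{i+1}\mid\mathcal G_i]=\lambda h_i-1$. So the identity in (6) holds with $e_i=E[h_{i+1}\mid\mathcal G_i]-1$.

Finally, $e_i$ is the difference between the conditional and the unconditional expectations of a uniformly bounded function of $(V_j)_{j\ge i+2}$. The bound in (6) follows from (1). □

We next associate densities with such Laplace transforms. Let $\varepsilon_0>0$ be a small constant depending only on $D$. For $s\le2D$, let $\mathcal C_s$ be the class of holomorphic functions $\Phi$ on $\{z\in\mathbf C^s:|z|<4\}$ that are real for real $z$ and satisfy
$$\Phi(0)=0,\qquad|\Phi(z)-\tfrac12z\cdot z|\le\varepsilon_0.$$
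Call $\Phi$ *normalized* if $\nabla\Phi(0)=0$ and $\Phi''(0)=\mathrm{Id}$. Cauchy's estimates give $\operatorname{Re}\Phi(it)\le-|t|^2/4$ for real $|t|\le3$.

Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to 1 on $[0,2]$ and to 0 on $[3,\infty)$. Put $\chi(t):=\chi_0(|t|)$ and
$$p_{\Phi,M}(x):=(2\pi)^{-s}\int_{\mathbf R^s}\chi(t)e^{M\Phi(it)-it\cdot x}\,dt.$$
This is a real function with integral 1. We write $p\approx q$ if $\|p-q\|_1\le Ce^{-cM}$.

If $\psi$ is smooth and supported in $|t|\le3$, integration by parts bounds its inverse Fourier transform:
$$|\check\psi(x)|\le C\|\psi\|_{C^{s+1}}(1+|x|)^{-s-1}.\tag{7}$$
In particular, replacing $\chi$ by another fixed smooth cutoff, equal to 1 on $|t|\le1$ and supported in $|t|\le3$, changes $p_{\Phi,M}$ only up to $\approx$.

The next lemma is a saddle point estimate, proved in the Appendix. Its constants depend only on $D$, and remain valid when $\varepsilon_0$ is decreased.

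LEMMA 4.2. *Let $\Phi\in\mathcal C_s$, let $M$ be large, and put $p:=p_{\Phi,M}$.*

(a) *We have $p(x)>0$ for $|x|\le M/10$, and $\int_{|x|\ge M/20}|p|\le Ce^{-cM}$.*

(b) *If $\Phi$ is normalized, then on $|x|\le M/10$ we have $p(x)=(2\pi M)^{-s/2}e^{-|x|^2/(2M)+\theta(x)}$, where*
$$|\theta(0)|\le C,\qquad|\nabla\theta(x)|\le C(M^{-1}+\varepsilon_0M^{-2}|x|^2).$$

Let $\bar p_{\Phi,M}$ be the restriction of $p_{\Phi,M}$ to $|x|\le M/10$, normalized to be a probability density. Then $\bar p_{\Phi,M}\approx p_{\Phi,M}$. For large $N$, the functions $\Psi$ and $\Psi_r:=\Psi+M^{-1}\log h_{r\ell}$ belong to $\mathcal C_D$. Put
$$\nu:=\bar p_{\Psi,M},\qquad q_r:=\bar p_{\Psi_r,M}.$$
The density $q_r$ is $\mathcal F_r$-measurable. The next construction is an approximate form of the coupling of intertwined Markov chains of Diaconis and Fill (1990).

LEMMA 4.3. *For every $n\ge1$ there are, on an extension, i.i.d. vectors $\zeta_1,\dots,\zeta_n$ with density $\nu$ and vectors $\rho_0,\dots,\rho_n$ with $|\rho_r|\le M$, such that* (4) *holds for all $r\le n$ outside an event of probability at most $Cn\ell^{D+2}\eta$.*

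PROOF. We first show that
$$E\big\|E[q_r(\cdot-Z_r)\mid\mathcal F_{r-1}]-q_{r-1}*\nu\big\|_1\le C\ell^{D+2}\eta.\tag{8}$$
By stationarity we may take $r=1$, and by Lemma 4.2 we may replace each $\bar p$ by $p$. Note that $e^{M\Psi}=\lambda^\ell$. Iterating (6), we find that the Fourier transform of the difference is
$$(\chi-\chi^2)\lambda^{2\ell}h_0+\chi\sum_{j=0}^{\ell-1}\lambda^{2\ell-1-j}E[e^{it\cdot(V_1+\dots+V_j)}e_j\mid\mathcal G_0],$$
where $\lambda$, $h_0$ and $e_j$ are evaluated at $it$. The first term has $C^{D+1}$ norm at most $Ce^{-cM}$. For the second, use $|\lambda(it)|\le1$, $|V_j|\le1$ and Cauchy's estimates for $e_j$. They show that its $C^{D+1}$ norm has expectation at most $C\ell^{D+2}\eta$. Now (7) gives (8).

We construct the vectors backward in time. Draw $\rho_n$ with conditional density $q_n$ given $\mathcal F_n$. Suppose that $\rho_r,\zeta_{r+1},\dots,\zeta_n$ have been constructed and are, given $\mathcal F_r$, independent with densities $q_r,\nu,\dots,\nu$. Given $\mathcal F_{r-1}$, the vector $y:=Z_r+\rho_r$ has density $E[q_r(\cdot-Z_r)\mid\mathcal F_{r-1}]$.

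Apply the maximal coupling conditionally on $\mathcal F_{r-1}$, using only $\mathcal F_{r-1}$, $y$ and new independent randomness. This gives a vector $y'$ with conditional density $q_{r-1}*\nu$, and $P(y'\ne y)$ is bounded by (8). Then draw $\rho_{r-1}$ with density proportional to $q_{r-1}(\cdot)\nu(y'-\cdot)$, and put $\zeta_r:=y'-\rho_{r-1}$.

Given $\mathcal F_{r-1}$, the pair $(\rho_{r-1},\zeta_r)$ has density $q_{r-1}\otimes\nu$. It is a function of $\mathcal F_r$, $\rho_r$ and the new randomness, and these are jointly independent of $(\zeta_{r+1},\dots,\zeta_n)$. So the induction continues. When $y=y'$, we have $Z_r=\zeta_r+\rho_{r-1}-\rho_r$, and summation gives (4). □

**5. The approximation theorem.** We use the dyadic scheme of Komlós, Major and Tusnády (1975), one coordinate at a time, as in Einmahl (1989) and Zaitsev (1998). We give a full proof because the error must remain $O(\log N)$ although the variance $M$ of the summands is large.

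LEMMA 5.1. *Let $\Phi\in\mathcal C_s$ be normalized, and let $\Phi_0$ be its restriction to the first $s-1$ coordinates. For large $M$ there is a measurable map $T:\mathbf R^{s-1}\times\mathbf R\to\mathbf R$ such that*
$$|T(u,\gamma)-\gamma|\le C\min\big\{M^{-1/2}(1+|u|^2+\gamma^2),\ 1+\varepsilon_0(|u|+|\gamma|)\big\}.$$
*Moreover, if $\sqrt M\,u$ has law $\approx p_{\Phi_0,M}$ and $\gamma$ is an independent $N(0,1)$ variable, then $\sqrt M\,(u,T(u,\gamma))$ has law $\approx p_{\Phi,M}$. For $s=1$, the variable $u$ is absent.*

PROOF. Let $\theta$ be as in Lemma 4.2(b), and put
$$\tilde\theta(y):=\chi\big(40y/\sqrt M\big)\,\theta(\sqrt M\,y),\qquad\tilde p(y):=(2\pi)^{-s/2}e^{-|y|^2/2+\tilde\theta(y)}.$$
On $|y|\le\sqrt M/20$, the function $\tilde p$ equals $M^{s/2}p_{\Phi,M}(\sqrt M\,y)$. Elsewhere it is bounded by the sum of the absolute value of this function and the Gaussian density. Hence $\tilde p\approx M^{s/2}p_{\Phi,M}(\sqrt M\,\cdot)$. Lemma 4.2(b) gives $|\theta|\le C(1+\varepsilon_0M)$, and so
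$$|\nabla\tilde\theta(y)|\le C_1M^{-1/2}(1+\varepsilon_0|y|^2)\mathbf 1\{|y|\le\sqrt M\}.$$
We take $\varepsilon_0$ so small that $4C_1\varepsilon_0\le1$.

Let $g$ be the probability density proportional to $\tilde p(u,\cdot)$, and let $T(u,\cdot)$ be the quantile transform from $N(0,1)$ to $g$. The marginal of $p_{\Phi,M}$ in the first $s-1$ coordinates is $p_{\Phi_0,M}$, so the assertion about laws follows.

For the estimate, let $r(v):=v^2$ for $|v|\le\sqrt M$ and $r(v):=2\sqrt M|v|-M$ otherwise. Put
$$\delta:=C_1M^{-1/2}(1+\varepsilon_0\min(|u|^2,M)),\qquad\delta':=C_1\varepsilon_0M^{-1/2}.$$
Then $|(\log g)'(v)+v|\le\delta+\delta'r(v)$. The function $b:=2\delta+8\delta'+\delta'r$ satisfies $|b'|\le1/2$, $0\le b''\le2\delta'$ and $vb'\ge\delta'r$. Thus $\Theta(v):=v-b(v)$ is an increasing bijection of $\mathbf R$. The density of $\Theta^{-1}(\gamma)$ has logarithmic derivative
$$-v+vb'+b(1-b')-\frac{b''}{1-b'}\ \ge\ -v+\delta+\delta'r\ \ge\ (\log g)'(v)$$
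almost everywhere. Its ratio to $g$ is therefore nondecreasing, and stochastic ordering gives $T\le\Theta^{-1}(\gamma)$, that is, $T-\gamma\le b(T)$. By symmetry,
$$|T-\gamma|\le2\delta+8\delta'+\delta'r(T).$$
Since $\delta'r(T)\le2C_1\varepsilon_0|T|\le|T|/2$ and $\delta\le C_1(1+\varepsilon_0|u|)$, we first obtain $|T|\le C(1+|u|+|\gamma|)$. Substituting this back, and using also $r(T)\le T^2$, gives both bounds. □

THEOREM 5.2. *Let $\zeta_1,\dots,\zeta_{2^J}$ be i.i.d. with density $\nu$. They can be coupled with i.i.d. $N(0,M\,\mathrm{Id})$ vectors $\omega_r$ so that, for all $y>0$,*
$$P\Big(\max_{n\le2^J}\Big|\sum_{r\le n}(\zeta_r-\omega_r)\Big|>C(J+1+y)\Big)\le e^{-y}+C2^Je^{-cM}.$$

PROOF. The function $\tilde\Psi(z,z'):=\frac12\{\Psi(z+z')+\Psi(z-z')\}$ is a normalized member of $\mathcal C_{2D}$, and $\tilde\Psi(z,0)=\Psi(z)$. Apply Lemma 5.1 successively to its last $D$ coordinates. For each $M'\ge M$, this gives a map $T_{M'}:\mathbf R^D\times\mathbf R^D\to\mathbf R^D$ with
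$$|T_{M'}(x,\gamma)-\gamma|\le C\min\big\{M'^{-1/2}(1+|x|^2+|\gamma|^2),\ 1+\varepsilon_0(|x|+|\gamma|)\big\}.\tag{9}$$
If $\sqrt{M'}x$ has law $\approx p_{\Psi,M'}$ and $\gamma$ is an independent standard Gaussian vector, then $\sqrt{M'}(x,T_{M'}(x,\gamma))$ has law $\approx p_{\tilde\Psi,M'}$. By the remark after (7), this is, up to $\approx$, the law of the sum and the difference of two independent vectors with density $\bar p_{\Psi,M'/2}$.

Applying Lemma 5.1 to the coordinates of $\Psi$ gives, in the same way, a map $T^*$ such that $\sqrt{2^JM}\,T^*(\gamma)$ has law $\approx p_{\Psi,2^JM}$. It satisfies (9) with $x=0$ and $M'=2^JM$.

Start with the Gaussian vectors $\omega_r$. For a dyadic interval $I\subseteq\{1,\dots,2^J\}$, put $M_I:=|I|M$ and $\omega_I:=\sum_{r\in I}\omega_r$. If $I$ has halves $I'$ and $I''$, put $\gamma_I:=(\omega_{I'}-\omega_{I''})/\sqrt{M_I}$. For the whole interval $I_*$, put $\gamma_*:=\omega_{I_*}/\sqrt{M_{I_*}}$. These vectors are independent and standard Gaussian. Define recursively
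$$x_{I_*}:=T^*(\gamma_*),\qquad y_I:=T_{M_I}(x_I,\gamma_I),\qquad x_{I'}:=\frac{x_I+y_I}{\sqrt2},\qquad x_{I''}:=\frac{x_I-y_I}{\sqrt2},$$
and let $\zeta'_r:=\sqrt M\,x_{\{r\}}$. Each splitting contributes at most $Ce^{-cM}$ in total variation. So $(\zeta'_r)_r$ can be coupled to equal $(\zeta_r)_r$ outside an event of probability $C2^Je^{-cM}$.

For small $\varepsilon_0$, the second bound in (9) gives
$$\max(|x_{I'}|,|x_{I''}|)\le\tfrac34|x_I|+C(1+|\gamma_I|).$$
Along each branch of the dyadic tree, it follows that
$$\sum|x_I|^2\le C\Big(J+1+|\gamma_*|^2+\sum|\gamma_I|^2\Big).$$
By the Haar expansion, $\sum_{r\le n}(\zeta'_r-\omega_r)$ is a linear combination, with coefficients bounded by 1, of $\sqrt{M_{I_*}}(x_{I_*}-\gamma_*)$ and of the vectors $\sqrt{M_I}(y_I-\gamma_I)$ along a single branch. By the first bound in (9), its norm is at most $C(J+1+|\gamma_*|^2+\sum|\gamma_I|^2)$.

For each branch, $|\gamma_*|^2+\sum|\gamma_I|^2$ is a chi-square variable with $D(J+1)$ degrees of freedom. It exceeds $u$ with probability at most $2^{D(J+1)/2}e^{-u/4}$. A union bound over the branches completes the proof. □

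**6. The remaining terms.** We now finish the proof of Theorem 1.1. The convergence of the series $\Sigma$ follows from Lemma 3.4. In (b), it suffices to consider large $N$.

PROOF OF THEOREM 1.1(b). Suppose first that $\Sigma$ is invertible. Let $J$ be minimal with $2^J\ell m\ge N$. Combine Lemma 4.3 with Theorem 5.2, taking $y=A\log N$. Since $(Lm)^2M=\ell m$, there is, on an extension, a standard Wiener process $B$ with $B_{r\ell m}=Lm(\omega_1+\dots+\omega_r)$. Outside an event of probability $CN^{-A}$,
$$\max_{r\le2^J}\Big|\sum_{i\le r\ell}U_i-\Gamma^{1/2}B_{r\ell m}\Big|\le Cm\log N.$$

Consider the oscillation inside a big block. By (1), the $V_i$ in that block whose indices have a given parity are within $\ell\eta$, in total variation, of independent variables. They are centered and bounded by 1, and their variances sum to $O(\ell/m)=O(\log N)$. By Bernstein's inequality, their partial sums are $O(\log N)$ outside an event of probability $C\ell\eta$. The corresponding sums of the $U_i$ are then $O(\log^2N)$. An incomplete block of length less than $m$ contributes $O(m)$.

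The oscillation of $B$ over an interval of length $\ell m\asymp\log^3N$ is $O(\log^2N)$ outside an event of probability $C\eta$. Finally, removing the noise changes the sums by $O(N\eta)$. By (2), replacing $\Gamma^{1/2}$ with $\Sigma^{1/2}$ costs $O(Nm\eta)$ on the event that $|B|\le N$ on $[0,N]$. A union bound over the big blocks proves (b) with $W=\Sigma^{1/2}B$.

In general, apply this argument to the projection of $\varphi$ on the range of $\Sigma$. It remains to treat the projection on the kernel, so we may assume that $\Sigma=0$. Put
$$P_i:=E[U_{i+1}\mid\mathcal G_i],\qquad R_i:=E[U_{i+1}\mid\mathcal G_{i-1}],\qquad\Delta_i:=U_i+P_i-P_{i-1}-R_i.$$
Both $P_i$ and $R_i$ are $O(m)$, and $E|R_i|\le Cm\eta$ by (1). The $\Delta_i$ are martingale differences. By stationarity and (2),
$$E|\Delta_i|^2=E|U_i+P_i|^2-E|P_{i-1}+R_i|^2=m\operatorname{tr}\Gamma+O(m^2\eta)=O(m^2\eta).$$
The inequalities of Doob and Markov now give $\max_{n\le N}|S_n|\le Cm$ outside an event of probability $CNm^2\eta$. □

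REMARK. The sums $S_n$, $n\le N$, differ by at most 1 from functions of $Y_1,\dots,Y_N$. We may therefore sample $(W_t)_{t\le N}$ from its conditional law given these variables, and so assume that it is a function of $Y_1,\dots,Y_N$ and an independent uniform variable.

PROOF OF THEOREM 1.1(a). Let $N_j:=2^{2^j}$. Choose successive intervals $E_j$ of $N_j$ positive integers, with $E_j$ preceded by a gap of length $\lceil C_2\log N_j\rceil$. On $E_j$, use the noise level $N_j^{-3/\alpha}$, which corresponds to $A=1$. Elsewhere use the noise level 1.

By (b), the remark and the invariance of $\mu$, we obtain Wiener processes $W^{(j)}$ on $[0,N_j]$. Each is a function of $(Y_i)_{i\in E_j}$ and of its own uniform variable. Outside an event of probability $C/N_j$, it approximates the partial sums over $E_j$ within $C\log^2N_j$. If $C_2$ is large, Theorem 3.3 gives
$$\beta_j:=\beta\big(\sigma(W^{(i)},i<j),\sigma(W^{(j)})\big)\le C/N_j.$$
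By the coupling lemma of Berbee (1979), there are, on an extension, independent processes $\tilde W^{(j)}$, distributed as the $W^{(j)}$, such that $P(\tilde W^{(j)}\ne W^{(j)})\le\beta_j$. Concatenate them to obtain a Wiener process $W$.

By the Borel–Cantelli lemma, almost surely only finitely many of the exceptional events occur. The gaps up to $E_j$ have total length $O(\log N_j)$, and $\varphi$ is bounded. Hence, for $n$ in the $j$th piece of $W$,
$$S_n-W_n=O\Big(\sum_{i\le j}\log^2N_i\Big)=O(\log^2N_j)\qquad\text{a.s.}$$
Since $n\ge N_{j-1}=N_j^{1/2}$, this is $O(\log^2n)$. □

## APPENDIX

PROOF OF LEMMA 3.1. Put $\Omega:=dd^cG$, $\Omega_1:=dd^cG^-(z)$ and $\Omega_2:=dd^cG^+(w)$. Let $S$ be any product of these currents, possibly empty. The current $(\Omega-\Omega_2)\wedge S$ has order zero and vanishes on the open set $\{G^+(w)>G^-(z)\}$. Off this set, the continuous function $G-G^-(z)$ vanishes. Multiplying the two and applying $dd^c$, we get
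$$(\Omega-\Omega_1)\wedge(\Omega-\Omega_2)\wedge S=0.$$
Induction on the exponent then yields
$$\Omega^k=\Omega\wedge\sum_{i+j=k-1}\Omega_1^i\wedge\Omega_2^j-\sum_{i+j=k,\ i,j\ge1}\Omega_1^i\wedge\Omega_2^j.$$

On the support of $\Omega_1^{k_-}$ we have $G^-(z)=0$ and $G=G^+(w)$. Hence $\Omega_1^{k_-+1}=0$ and $\Omega\wedge\Omega_1^{k_-}=\Omega_2\wedge\Omega_1^{k_-}$. The symmetric relations hold for $\Omega_2^{k_+}$.

Every term of the first sum has $i\ge k_-$ or $j\ge k_+$. So only two of its terms survive, and each contributes $\Omega_1^{k_-}\wedge\Omega_2^{k_+}$. Only this product survives in the second sum. Thus $\Omega^k=T_-(z)\wedge T_+(w)$, and taking the product with $R$ gives $\mu\otimes\mu$. □

PROOF OF LEMMA 4.2. Let $h\in\mathbf R^s$ with $|h|\le1/5$, and suppose that $|x|\le M/10$ or $h\cdot x\ge0$. Rotate so that $h$ lies on the first axis, and let
$$Q:=\{t:|t_1|\le1,\ |(t_2,\dots,t_s)|\le1\}.$$
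On $Q$ we have $\chi=1$. Restrict the integral defining $p$ to $Q$, and shift the contour in the first variable. The discarded parts have $|t|\ge1$, and $\operatorname{Re}\Phi(h'+it)\le(|h'|^2-|t|^2)/2+\varepsilon_0$ for real $h'$. Therefore
$$p(x)=(2\pi)^{-s}\int_Qe^{M\Phi(h+it)-(h+it)\cdot x}\,dt+O(e^{-M/4}).\tag{10}$$
The same formula holds for $\nabla p$, with the factor $-(h+it)$ inserted.

If $|x|\ge M/20$, take $h=x/(20|x|)$. Then (10) gives $|p(x)|\le Ce^{-M/1000}$. By (7), we also have $|p(x)|\le CM^{s+1}(1+|x|)^{-s-1}$. Integrating the minimum of these two bounds proves the tail estimate in (a).

If $|x|\le M/10$, the contraction principle gives a real $h$ with $|h|\le1/5$ and $\nabla\Phi(h)=x/M$. On $Q$, Cauchy's estimates give
$$\Phi(h+it)-\Phi(h)-it\cdot\nabla\Phi(h)=-\tfrac12t\cdot\Phi''(h)t+O(\varepsilon_0|t|^3),$$
and the real part is at most $-|t|^2/4$. Dropping the cubic term changes the exponential of $M$ times this expression by at most $CM|t|^3e^{-M|t|^2/4}$. Since $e^{M\Phi(h)-h\cdot x}\ge e^{-M/10}$, the remainder in (10) is negligible, and
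$$p(x)=(2\pi M)^{-s/2}(\det\Phi''(h))^{-1/2}e^{M\Phi(h)-h\cdot x}\big(1+O(M^{-1/2})\big)>0.$$
In the formula for $\nabla p$, the Gaussian part of the term containing $t$ vanishes by symmetry. This gives $\nabla\log p(x)=-h+O(M^{-1})$.

If $\Phi$ is normalized, then $h=x/M+O(\varepsilon_0|x|^2/M^2)$, and (b) follows. □
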